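# Drawings, flips and the lattice diagram conjectures for a partition with a hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectures of F. Bergeron, N. Bergeron, Garsia, Haiman and Tesler on the derivatives of the determinant of a Ferrers diagram with one arbitrary cell removed, including their four-term recursion. We do so by decomposing every Garsia–Haiman module as a module over its last pair of variables. The summands are identified by adapting Aval's method of drawings and flips. We also prove a version for every point of the Hilbert scheme.

## 1. Introduction

For a set $D\subset\mathbb N^2$ of $n$ cells, let $\Delta_D=\det(x_k^ay_k^b)_{k\in[n],\,(a,b)\in D}$. Let $M_D$ be the span of its partial derivatives of all orders. This is a bigraded $\mathfrak S_n$-module. Write $C_D$ for its Frobenius series, with $t$ recording the $x$-degree and $q$ the $y$-degree. We identify a partition $\mu$ with $\{(a,b):b<\mu_{a+1}\}$. Haiman's $n!$ theorem [H] says that $M_\mu$ is the regular representation and that $C_\mu$ is the modified Macdonald polynomial $\tilde H_\mu$.

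Throughout, $N=n+1$ and $\mu\vdash N$. For $(i,j)\in\mu$, let $\mu/ij$ be $\mu$ with this cell removed. The *shadow* of the hole is the partition
$$\tau=\{(a,b)\in\mathbb N^2:(a+i,b+j)\in\mu\}.$$
Macdonald's Pieri coefficients are defined by $\partial_{p_1}\tilde H_\tau=\sum_c\gamma_{\tau,c}\tilde H_{\tau\setminus c}$, where $c$ runs over the removable corners of $\tau$.

Our first result settles Conjectures I.2 and I.3 of [BBGHT].

**Theorem A.** *For every $\mu\vdash n+1$ and every $(i,j)\in\mu$, the module $M_{\mu/ij}$ is a direct sum of $|\tau|$ regular representations of $\mathfrak S_n$, and*
$$C_{\mu/ij}=\sum_{c}\gamma_{\tau,c}\,\tilde H_{\mu\setminus(c+(i,j))}.$$

By [BBGHT, Theorem I.1], this proves the conjectured four-term recursion
$$(t^\ell-q^\alpha)C_{\mu/ij}=(t^\ell-q^{\alpha+1})C_{\mu/i,j+1}+(t^{\ell+1}-q^\alpha)C_{\mu/i+1,j}-(t^{\ell+1}-q^{\alpha+1})C_{\mu/i+1,j+1}.$$
Here $\alpha$ and $\ell$ are the arm and leg of $(i,j)$, and terms whose hole lies outside $\mu$ are zero.

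### The structure theorem

Let $S=\mathbb C[x,y]$. For an ideal $I\subset S$ of finite colength, let $\omega_I=(S/I)^*$, and let $w=(w_1,\dots,w_m)$ generate this $S$-module. Let $\Lambda$ be the exterior algebra on $\theta_1,\dots,\theta_m$. For $J=\{j_1<\dots<j_r\}$ write $\theta_J=\theta_{j_1}\cdots\theta_{j_r}$. Define the $S$-linear contraction
$$\kappa:S\otimes\Lambda^r\to\omega_I\otimes\Lambda^{r-1},\qquad \kappa(\theta_J)=\sum_{p=1}^r(-1)^{p-1}w_{j_p}\otimes\theta_{J\setminus j_p},$$
and let $K_r(w)$ be its image.

For the monomial ideal $I_\mu=(x^ay^b:(a,b)\notin\mu)$, let $\varepsilon_{a,b}$, $(a,b)\in\mu$, be the basis of $\omega_{I_\mu}$ dual to the monomials. Thus $x\varepsilon_{a,b}=\varepsilon_{a-1,b}$ and $y\varepsilon_{a,b}=\varepsilon_{a,b-1}$, where a negative index gives zero. List the corners of $\mu$ as $c_k=(a_k,b_k)$, with $a_1<\dots<a_m$ and $b_1>\dots>b_m$. Put
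$$K_r(\mu)=K_r(\varepsilon_{c_1},\dots,\varepsilon_{c_m}),$$
graded by $\deg\varepsilon_{a,b}=(a,b)$ and $\deg\theta_k=c_k$.

**Theorem B.** *There are $\mathbb Z^2$-graded $\mathfrak S_n$-modules $V_1,\dots,V_m$ and an isomorphism of bigraded $\mathfrak S_n$-modules*
$$M_\mu\cong\bigoplus_{r=1}^mV_r\otimes K_r(\mu)$$
*under which $\partial_{x_N},\partial_{y_N}$ act as $x,y$ on the second factors. Moreover $\bigoplus_rV_r^{\oplus\binom{m-1}{r-1}}\cong\mathbb C[\mathfrak S_n]$.*

Let $P_I$ be the fibre of the Procesi bundle at an ideal $I$ of colength $N$ (see §3). It is a quotient of $\mathbb C[x_1,y_1,\dots,x_N,y_N]$.

**Theorem C.** *For every such $I$ and every $f\in S$, the module $f(x_N,y_N)P_I$ is a direct sum of $\dim f(S/I)$ regular representations of $\mathfrak S_n$. In particular, the Jordan form of $f(x_N,y_N)$ on $P_I$ consists of $n!$ copies of the Jordan form of $f$ on $S/I$.*

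### Previous results

Haiman's theorem gives Theorem A when the hole is a corner or is $(0,0)$. The upper bound $\dim M_{\mu/ij}\le|\tau|\,n!$ and some special cases are in [BBGHT]. Aval [Av2] extended the bound to several holes. Aval, F. Bergeron and N. Bergeron [ABB] settled the part of $y$-degree zero.

Recently Guo, Kang, Su and Xiong [GKSX] proved the $n!/k$ conjecture of Bergeron and Garsia [BG]. They describe the sums and intersections of the modules $M_{\mu\setminus c}$ for *corners* $c$. To my knowledge the case of an arbitrary hole has remained open, and Theorems A, B and C are new.

### Method

For hooks, Aval [Av] indexes monomial derivatives by drawings made of crossed and blank boxes. He proves spanning from the leading terms of explicit annihilators. He proves independence by pairing the crosses of one drawing with the blanks of another, and showing that no drawing is its own descendant.

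In §2 we carry out this scheme for $K_r(\mu)$, where it works for all shapes. It gives a presentation of $K_r(\mu)$, which lets us recognise these modules inside the Procesi bundle in §4. The geometric input, Lemmas 2 and 3, is due to [GKSX]. We include proofs, so that the argument rests only on published results.

## 2. Drawings

Put $a_0=-1$ and $u_k=a_k-a_{k-1}$, and write $u(J)=\sum_{k\in J}u_k$. Let $J_{<k}$ and $J_{\le k}$ denote the evident subsets of $J$.

A *drawing of size $r$* is a tuple $D=(J,k,a,b)$, where $J\subset[m]$ has $r$ elements, $k\in J$ is the *mark*, and
$$u(J_{<k})\le a<u(J_{\le k}),\qquad 0\le b\le b_k.$$
We picture an $x$-column of $a_k$ boxes carrying $a$ crosses and a $y$-column of $b_k$ boxes carrying $b$ crosses. The *monomial* of $D$ is $x^ay^b\theta_J$. The number of drawings of size $r$ is
$$\binom{m-1}{r-1}\sum_ku_k(b_k+1)=N\binom{m-1}{r-1}.$$

The *flip* of $D$ exchanges crosses and blanks. It is the drawing $(J^c\cup k,\,k,\,a_k-a,\,b_k-b)$. The involution $J\mapsto J^c\cup k$ occurs in [BG], and related index sets occur in the heuristic decompositions of [BBGHT].

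Let $L$ be the kernel of $\kappa:S\otimes\Lambda^1\to\omega_{I_\mu}$. Let $L^r\subset S\otimes\Lambda^r$ be the span of the products of $r$ elements of $L$. The Leibniz rule gives $\kappa(L^r)=0$.

**Proposition 1.** *The map $\kappa$ induces an isomorphism $(S\otimes\Lambda^r)/L^r\cong K_r(\mu)$. The elements $\delta_D=x^ay^b\kappa(\theta_J)$, for $D$ a drawing of size $r$, form a basis. In particular $\dim K_r(\mu)=N\binom{m-1}{r-1}$.*

*Proof.* It suffices to show that the monomials of drawings span the quotient and that the $\delta_D$ are independent.

*Spanning.* The following elements lie in $L$:
$$\rho_1=x^{u_1}\theta_1,\qquad \rho_k=x^{u_k}\theta_k-y^{b_{k-1}-b_k}\theta_{k-1}\quad(k>1),$$
$$\eta_k=y^{b_k+1}\theta_k,\qquad \sigma_{kl}=y^{b_k-b_l}\theta_k-x^{a_l-a_k}\theta_l\quad(k<l).$$
Let $J=\{j_1<\dots<j_r\}$ and $k=j_p$. Multiplying from the right, we get
$$\sigma_{j_pj_{p+1}}\cdots\sigma_{j_{r-1}j_r}\,\eta_{j_r}=y^{b_k+1}\theta_{j_p}\cdots\theta_{j_r}.$$
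Multiply this on the left by $\rho_{j_1}\cdots\rho_{j_{p-1}}$, and consider also $\rho_{j_1}\cdots\rho_{j_r}$. We obtain elements of $L^r$ of the forms
$$x^{u(J_{<k})}y^{b_k+1}\theta_J+\cdots\qquad\text{and}\qquad x^{u(J)}\theta_J+\cdots,$$
where the omitted terms involve only sets whose sum of elements is smaller than that of $J$.

Suppose that $x^ay^b\theta_J$ is not the monomial of a drawing. Then either $a\ge u(J)$, or there is $k\in J$ with $u(J_{<k})\le a<u(J_{\le k})$ and $b>b_k$. In both cases it is a multiple of one of the displayed leading terms. Induction on the sum of the elements of $J$ proves spanning.

*Independence.* For $D=(J,k,a,b)$, let $\beta_D$ be the functional that extracts the coefficient of $\varepsilon_{a_k-a,\,b_k-b}\otimes\theta_{J\setminus k}$. Up to sign, it multiplies by the monomial of the flip of $D$ and takes the coefficient of $\varepsilon_{0,0}\otimes\theta_{[m]}$. We have $\beta_D(\delta_D)=\pm1$.

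Call $D'=(J',k',a',b')\ne D$ a *child* of $D$ if $\beta_D(\delta_{D'})\ne0$. In that case there is $l\in J'$ with
$$J'\setminus l=J\setminus k,\qquad a_l-a'=a_k-a,\qquad b_l-b'=b_k-b.$$
The mark of a drawing is determined by $J$ and $a$, so $l=k$ would give $D'=D$. Hence $l\neq k$: in passing to a child, the mark $k$ leaves the set and $l$ enters.

If $l>k$, then $J'_{\le l}\subset J_{<k}\cup\{k+1,\dots,l\}$. Therefore
$$a'=a+u_{k+1}+\dots+u_l\ge u(J'_{\le l}).$$
Since $a'<u(J'_{\le k'})$, we conclude that
$$l>k\ \Longrightarrow\ k'>l.\tag{1}$$

Suppose there were a cycle of drawings, each a child of the preceding one. Let $k^*$ be the largest mark in the cycle. At some step $k^*$ leaves the set, so at another step it enters. At that step $l=k^*>k$, and (1) produces a mark larger than $k^*$. This is a contradiction.

So the drawings can be ordered to make the matrix $(\beta_D(\delta_{D'}))$ triangular, with diagonal entries $\pm1$. ∎

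## 3. The geometric input

Let $H_N$ be the Hilbert scheme of ideals of colength $N$ in $S$. It is smooth and irreducible of dimension $2N$. Let $B_N$ be the tautological bundle, with fibres $S/I$, and put $\omega=B_N^\vee$. The isospectral Hilbert scheme $X_N\subset H_N\times(\mathbb C^2)^N$ is the reduced scheme of tuples $(I,p_1,\dots,p_N)$ such that $I$ has cycle $\sum p_k$. Write $p_k=(x_k,y_k)$. The Procesi bundle $P_N$ is the direct image of $\mathcal O_{X_N}$ on $H_N$.

We use three published facts.

**(H1)** [H, §3] The scheme $X_N$ is the blow-up of $(\mathbb C^2)^N$ along the ideal $\mathfrak J$ generated by the alternating polynomials. The sheaf $P_N$ is locally free, its fibres are regular representations, and $P_N^\vee\cong P_N\otimes(\det B_N)^{-1}$. Its fibre at $I_\mu$ is $\mathbb C[\mathbf x,\mathbf y]/\{g:g(\partial)\Delta_\mu=0\}$.

**(H2)** (Cheah and Tikhomirov, see [H, §3.5]; [ES].) The nested Hilbert scheme $Y=\{I\subset I'\}\subset H_N\times H_n$ is smooth and irreducible of dimension $2N$. Let $p_N$ be the support of $I'/I$. The map $(I,p_N):Y\to H_N\times\mathbb C^2$ identifies $Y$ with $\operatorname{Proj}\operatorname{Sym}\omega$, where $\omega$ is viewed as a sheaf on $H_N\times\mathbb C^2$. On $Y$ there is an exact sequence
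$$0\to\mathcal O(-1)\to B_N\to B_n\to0.\tag{2}$$
Here and below we omit pullbacks from the notation.

**(H3)** For $h:[d']\to[N]$, let $\Gamma_h\subset(\mathbb C^2)^N\times(\mathbb C^2)^{d'}$ be the subspace $\{p'_k=p_{h(k)}\text{ for all }k\}$. Let $d\le d'$. Take the reduced union of the $\Gamma_h\cap\{x_N=0\}$ over all $h$ with $N\notin h([d])$. Its coordinate ring is free over $\mathbb C[\mathbf y]=\mathbb C[y_1,\dots,y_N]$. After relabelling, this is the case $Y(1,1,d)$ of Haiman's common basis theorem for polygraphs [H, Definition 4.3.1 and the theorem following it].

All our theorems are trivial for $n=0$, so assume $n\ge1$. Let $E$ be the pullback of $P_n$ to $Y$. For $U\subset H_N$, let $Y_U$ be its preimage in $Y$.

**Lemma 2** (see [GKSX, §3])**.** *Let $U$ be affine and open. Then $H^0(Y_U,E)=H^0(U,P_N)$, and for $p>0$ and $d\ge0$,*
$$H^p(Y_U,E\otimes B_n^{\otimes d})=H^p(Y_U,E\otimes B_n^{\otimes d}(-1))=0.$$

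*Proof.* The scheme $\tilde Y=Y\times_{H_n}X_n$ is finite and flat over $Y$, hence Cohen–Macaulay. Over the locus of distinct points it is the ordered configuration space, so it is integral. There is a proper birational map $g:\tilde Y\to X_N$, and $\tilde Y$ is a closed subscheme of $Y\times_{H_N\times\mathbb C^2}X_N$.

Let $\mathcal E$ be the bundle $B_n^{\otimes d}$ on $\tilde Y$. Let $\mathcal A$ be the image of $B_N^{\otimes d}\to g_*\mathcal E$ on $X_N$. We claim that
$$\mathcal A\to Rg_*\mathcal E\ \text{ is an isomorphism.}\tag{3}$$

*Step 1: $\mathcal A$ is flat over $\mathbb C[\mathbf y]$.* For $d'\geq d$, let $A_{d'}$ be the coordinate ring of the reduced union of the $\Gamma_h$ with $h:[d']\to[N]$ and $N\notin h([d])$. Simultaneous translation in the $x$-direction identifies this union with $\mathbb A^1$ times the union in (H3). So $A_{d'}$ is free over $\mathbb C[\mathbf y]$.

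Take $d'=d+vN$, and let $\mathfrak S_N^{\,v}$ permute the last $v$ blocks of $N$ points. Restrict the part of $A_{d'}$ that is alternating in every block to the components on which each block equals $(p_1,\dots,p_N)$. This restriction is injective: an alternating function vanishes on $\Gamma_h$ unless $h$ is bijective on each block, and the remaining components are permutations of the chosen ones. Its image is $\mathfrak J^vA_d$. Hence $\mathfrak J^vA_d$ is a summand of a free $\mathbb C[\mathbf y]$-module.

The sheaf $\mathcal A$ is torsion-free, so it is the image of the evaluation map
$$\mathcal O_{X_N}[p'_1,\dots,p'_d]\to\bigoplus_{h:[d]\to[n]}\mathcal O_{X_N}.$$
By (H1), it is therefore the sheaf associated with $\bigoplus_v\mathfrak J^vA_d$. This proves flatness.

*Step 2: proof of (3).* Let $\mathcal C$ be the cone of the map. Suppose that $\mathcal C\neq0$, and localise at a generic point $\zeta$ of its support. The cohomology of $\mathcal C_\zeta$ has finite length and lies in nonnegative degrees.

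Let $\ell$ and $\nu$ be the length and the socle dimension at $p_N$ of the subscheme corresponding to $\zeta$. By the Hilbert–Burch theorem, its local ideal lies in the $\nu$-th power of the maximal ideal. Thus
$$\ell\ge\binom{\nu+1}2\ge2\nu-1.$$
By (H2), the localised $\tilde Y$ is closed in $\mathbb P^{\nu-1}$ over $\mathcal O_{X_N,\zeta}$, and $\mathcal E$ is a quotient of the trivial bundle $B_N^{\otimes d}$ on that projective space. If $\nu=1$, this gives $\mathcal C_\zeta=0$. So $\nu\ge2$. Right exactness of top cohomology then gives $H^p(\mathcal C_\zeta)=0$ for $p\ge\nu-1$.

For $p\le\nu-2$, use the exact sequence of local cohomology
$$H^p_{g^{-1}(\zeta)}(\mathcal E)\to H^p(\mathcal C_\zeta)\to H^{p+1}_\zeta(\mathcal A).$$
There are $\ell-1$ indices $k<N$ with $p_k=p_N$ at $\zeta$. By Step 1, the corresponding elements $y_k-y_N$ form a regular sequence on $\mathcal A_\zeta$. So $\mathcal A_\zeta$ has depth at least $\ell-1\ge\nu$, and the right term vanishes.

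It also follows that $\zeta$ has codimension at least $\ell-1$. Every point of $g^{-1}(\zeta)$ therefore has codimension at least $(\ell-1)-(\nu-1)\ge\nu-1$ in the Cohen–Macaulay variety $\tilde Y$. So the left term vanishes too. Thus $\mathcal C_\zeta=0$, a contradiction, and (3) holds.

*Step 3.* The case $d=0$ of (3) gives $H^0(Y_U,E)=H^0(U,P_N)$. For general $d$, (3) gives the first vanishing and shows that
$$H^0(U,P_N\otimes B_N^{\otimes(d+1)})\to H^0(Y_U,E\otimes B_n^{\otimes(d+1)})$$
is onto. This map factors through $H^0(Y_U,E\otimes B_n^{\otimes d}\otimes B_N)$. Tensoring (2) with $E\otimes B_n^{\otimes d}$ now gives the second vanishing. ∎

Let $\mathbb T=(\mathbb C^*)^2$. From now on, $U$ is a $\mathbb T$-stable affine neighbourhood of $I_\mu$ on which the monomials of $\mu$ form a basis of $B_N$. By Sumihiro's theorem we may shrink $U$ into any $\mathbb T$-stable open neighbourhood of $I_\mu$.

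Let $w_k\in H^0(U,\omega)$ extract the coefficient of $x^{a_k}y^{b_k}$. After shrinking $U$, the $w_k$ generate $\omega$ over $\mathcal O_U[x,y]$. The assignment $\theta_k\mapsto w_k$ gives an equivariant closed embedding
$$Y_U\subset U\times\mathbb C^2\times\mathbb P,\qquad \mathbb P=\operatorname{Proj}\operatorname{Sym}\Lambda^1\cong\mathbb P^{m-1}.$$
The fibre of $Y_U$ over $(I_\mu,0)$ is all of $\mathbb P$. As a set, this is the whole fibre over $I_\mu$.

On $\mathbb P$, and by pullback on $Y_U$, put
$$F=\ker(\Lambda^1\otimes\mathcal O\to\mathcal O(1)),\qquad T_r=(\Lambda^r\otimes\mathcal O)/\textstyle\bigwedge^rF\cong\Omega_{\mathbb P}^{r-1}(r),\qquad T=\bigoplus_{r=1}^mT_r.$$
The bundle $T_r$ has rank $\binom{m-1}{r-1}$. With $T_0=T_{m+1}=0$, there are exact sequences
$$0\to T_{r+1}(-1)\to\Lambda^r\otimes\mathcal O\to T_r\to0\qquad(0\le r\le m).\tag{4}$$
Ignoring the torus action, $T_r\cong\bigwedge^{m-r}F^\vee$. In particular $T_m\cong\mathcal O$ and $T^\vee\cong T(-1)$. Up to a twist, $T$ is Beilinson's tilting bundle [Be]; compare its use for determinantal varieties in [BLV].

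**Lemma 3** (see [GKSX, §4])**.** *On $Y_U$ we have $H^{p}(T(-1))=0$ for $p>0$, and $E$ is a direct summand of a finite sum of copies of $T$.*

*Proof.* The surjections $\Lambda^1\otimes\mathcal O\to\mathcal O(1)$ and $B_N^\vee\to\mathcal O(1)$ factor through each other, because the $w_k$ generate $\omega$. Computing their fibre product in two ways gives $F\oplus\mathcal O^N\cong B_n^\vee\oplus\mathcal O^m$. So $T$ and $T\otimes T$ are summands of sums of bundles $B_n^{\otimes d}$.

Also, $\mathcal O$ is a summand of $E$, and $E^\vee\cong E(-1)$ by (H1) and (2). Lemma 2 therefore gives the first assertion, as well as
$$\operatorname{Ext}^{>0}(T,T)=\operatorname{Ext}^{>0}(T,E)=\operatorname{Ext}^{>0}(E,T)=0.$$

Let $\mathcal G$ be coherent on $Y_U$, with $\operatorname{Ext}^{>0}(T,\mathcal G)=0$. Induction on $a$, using (4), gives $H^p(\mathcal G\otimes T(-a))=0$ for $p\ge a\ge1$. So $\mathcal G$ is $0$-regular in the sense of Castelnuovo–Mumford, and hence globally generated. Generators of the finite $\mathcal O(U)$-module $\operatorname{Hom}(T,\mathcal G)$ thus define a surjection $T^{\oplus v}\to\mathcal G$. Its kernel $\mathcal G'$ again satisfies $\operatorname{Ext}^{>0}(T,\mathcal G')=0$.

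Start from $\mathcal G_0=E$ and form successive kernels $\mathcal G_1,\mathcal G_2,\dots$ in this way. Then
$$\operatorname{Ext}^1(E,\mathcal G_1)\cong\operatorname{Ext}^2(E,\mathcal G_2)\cong\dots\cong H^m(Y_U,E^\vee\otimes\mathcal G_m)=0,$$
since $Y_U$ is closed in a $\mathbb P^{m-1}$ over an affine scheme. So the first surjection splits. ∎

## 4. Decomposing the Procesi bundle

Let $x,y$ act on $P_N$ as $x_N,y_N$. Write $w(I)$ for the values of $w_1,\dots,w_m$ at $I\in U$.

**Proposition 4.** *There are $\mathbb T\times\mathfrak S_n$-modules $V'_r$ with $\bigoplus_r(V'_r)^{\oplus\binom{m-1}{r-1}}\cong\mathbb C[\mathfrak S_n]$ as $\mathfrak S_n$-modules, such that for all $I$ near $I_\mu$,*
$$P_I\cong\bigoplus_{r=1}^mV'_r\otimes K_r(w(I)),\qquad \dim K_r(w(I))=N\binom{m-1}{r-1}.$$
*The isomorphism respects $S$ and $\mathfrak S_n$. At $I=I_\mu$ it also respects $\mathbb T$.*

*Proof. Step 1: an equivariant splitting of $E$.* Put $G=\mathbb T\times\mathfrak S_n$. On $\mathbb P$ we have $\operatorname{End}(T_r)=\mathbb C$ and $\operatorname{Hom}(T_r,T_{r'})=0$ for $r<r'$ [Be]. By Lemma 3 and the Krull–Schmidt theorem, $E|_{\mathbb P}\cong\bigoplus_rT_r^{\oplus v_r}$ for some integers $v_r$.

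Consider the maps $\phi\in\operatorname{Hom}_{\mathbb P}(T_r,E)$ such that $\psi\phi=0$ for every $\psi\in\operatorname{Hom}_{\mathbb P}(E,T_r)$. They form a $G$-stable subspace, and they are exactly the maps whose component in $T_r^{\oplus v_r}$ is zero. Let $V'_r$ be a $G$-stable complement. The evaluation map $\bigoplus_r V'_r\otimes T_r\to E|_{\mathbb P}$ is block triangular with invertible diagonal blocks, so it is an isomorphism. Taking one fibre gives the assertion about $\mathbb C[\mathfrak S_n]$.

The restriction $\operatorname{Hom}_{Y_U}(T_r,T)\to\operatorname{Hom}_{\mathbb P}(T_r,T)$ is onto, because maps can be pulled back along the retraction $Y_U\to\mathbb P$. By Lemma 3, the same holds with $E$ in place of $T$. Since $G$ is reductive, $V'_r$ lifts equivariantly to $\operatorname{Hom}_{Y_U}(T_r,E)$.

The lifted evaluation map is an isomorphism along the fibre over $I_\mu$. As $Y_U\to U$ is proper, it is an isomorphism everywhere after shrinking $U$. Put $R=\mathcal O(U)$. Lemma 2 gives an equivariant isomorphism of $R[x,y]$-modules
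$$H^0(U,P_N)\cong\bigoplus_rV'_r\otimes H^0(Y_U,T_r).\tag{5}$$

*Step 2: generators and relations.* The ring $H^0(Y_U,\mathcal O)=H^0(U,P_N)^{\mathfrak S_n}$ is a quotient of $R[\mathbf x,\mathbf y]^{\mathfrak S_n}$. By Weyl's theorem, it is generated over $R$ by $x_N$, $y_N$ and the elements
$$\sum_{k\le n}x_k^ay_k^b=\operatorname{tr}(x^ay^b\mid B_N)-x_N^ay_N^b.$$
So it is a quotient of $R[x,y]$. By (4) and Lemma 3, the map
$$R[x,y]\otimes\Lambda^r\to H^0(Y_U,T_r)$$
is therefore onto.

Let $\mathbf L$ be the kernel of $R[x,y]\otimes\Lambda^1\to H^0(U,\omega)$. Its elements give sections of $F$. Hence we get a surjection
$$\mathbf K_r:=(R[x,y]\otimes\Lambda^r)/\mathbf L^r\twoheadrightarrow H^0(Y_U,T_r).\tag{6}$$
The module $\mathbf K_r$ is killed by the $r$-th power of the universal ideal, so it is finite over $R$. The image of $\mathbf L$ in $S\otimes\Lambda^1$ at $I_\mu$ is $L$, so the fibre of $\mathbf K_r$ there is $(S\otimes\Lambda^r)/L^r$.

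*Step 3: applying the drawings.* Put $d_r=N\binom{m-1}{r-1}$. By Proposition 1 and Nakayama's lemma, $\mathbf K_r$ is generated near $I_\mu$ by the $d_r$ monomials of drawings. On the other hand, $Y\to H_N$ is generically finite of degree $N$, so the target of (6) has generic rank $d_r$.

Over a domain, a surjection from a free module of rank $d_r$ onto a module of generic rank $d_r$ is an isomorphism. So near $I_\mu$ the module $\mathbf K_r$ is free of rank $d_r$, and (6) is an isomorphism.

Finally, contraction gives a map of vector bundles $\kappa:\mathbf K_r\to\omega\otimes\Lambda^{r-1}$. By Proposition 1 it is injective on the fibre at $I_\mu$, and hence on all nearby fibres. It thus identifies the fibre of $\mathbf K_r$ at $I$ with $K_r(w(I))$. Taking fibres in (5) completes the proof. ∎

**Proof of Theorem B.** By (H1), the map $g\mapsto g(\partial)\Delta_\mu$ identifies $P_{I_\mu}\otimes\mathrm{sgn}$ with $M_\mu$. It turns $x_N,y_N$ into $\partial_{x_N},\partial_{y_N}$ and sends bidegree $d$ to $\deg\Delta_\mu-d$. In the grading of Proposition 4, $\varepsilon_{a,b}$ and $\theta_k$ have degrees $-(a,b)$ and $-c_k$. So we may take $V_r=V'_r\otimes\mathrm{sgn}$, regraded by $d\mapsto\deg\Delta_\mu-d$. ∎

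## 5. Proofs of Theorems A and C

We use two immediate properties of contraction. First, $fK_r(w)=K_r(fw)$ for $f\in S$. Second, suppose that $w_k=0$ for all $k$ outside a set $\Sigma\subset[m]$. Then
$$\bigoplus_rK_r(w)\cong\Big(\bigoplus_rK_r(w|_\Sigma)\Big)\otimes\Lambda[\theta_k:k\notin\Sigma],\tag{7}$$
compatibly with the degree in the $\theta$'s. Indeed, $\kappa(\theta_J\theta_{J'})=\kappa(\theta_J)\theta_{J'}$ for $J\subset\Sigma$ and $J'\subset\Sigma^c$.

### Proof of Theorem A

The polynomial $\Delta_\mu$ is invariant under simultaneous translation of all $N$ points, and so is every element of $M_\mu$. Hence setting $x_N=y_N=0$ is injective on $M_\mu$. Moreover, on $M_\mu$ we have $\partial_{x_N}=-\sum_{k\le n}\partial_{x_k}$, and likewise for $y$. Laplace expansion gives
$$\partial_{x_N}^i\partial_{y_N}^j\Delta_\mu\big|_{x_N=y_N=0}=\pm\, i!\,j!\,\Delta_{\mu/ij}.$$
Together with Theorem B, these facts give isomorphisms of bigraded $\mathfrak S_n$-modules
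$$M_{\mu/ij}\cong\partial_{x_N}^i\partial_{y_N}^jM_\mu\cong\bigoplus_rV_r\otimes x^iy^jK_r(\mu).\tag{8}$$

Let $\Sigma=\{k:a_k\ge i,\ b_k\ge j\}$. The corners of $\tau$ are the cells $c_k-(i,j)$ for $k\in\Sigma$. The element $x^iy^j\varepsilon_{c_k}$ is the corresponding generator of $\omega_{I_\tau}$ if $k\in\Sigma$, and is zero otherwise. So (7) gives
$$\bigoplus_rx^iy^jK_r(\mu)\cong\Big(\bigoplus_rK_r(\tau)\Big)\otimes\Lambda[\theta_k:k\notin\Sigma].\tag{9}$$
Here each $\theta_k$ keeps its degree $c_k$. By Proposition 1 applied to $\tau$,
$$\sum_r\dim\big(x^iy^jK_r(\mu)\big)\,\xi^{r-1}=|\tau|(1+\xi)^{|\Sigma|-1}(1+\xi)^{m-|\Sigma|}=|\tau|(1+\xi)^{m-1}.$$
Thus (8) becomes
$$M_{\mu/ij}\cong\bigoplus_rV_r^{\oplus|\tau|\binom{m-1}{r-1}}\cong\mathbb C[\mathfrak S_n]^{\oplus|\tau|},$$
which is the first assertion.

For the Frobenius series, put $z_k=t^{a_k}q^{b_k}$ and $\bar z_k=t^{-i}q^{-j}z_k$. The $\bar z_k$ with $k\in\Sigma$ are the weights of the corners of $\tau$. Write $\operatorname{ch}$ for the bigraded Hilbert series, and set
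$$\chi_\tau(\xi)=\sum_r\operatorname{ch}K_r(\tau)\,\xi^{r-1}.$$
This polynomial has degree less than $|\Sigma|$, and the $\bar z_k$ are distinct. By Lagrange interpolation there are unique $g_k\in\mathbb Q(q,t)$ with
$$\chi_\tau(\xi)=\sum_{k\in\Sigma}g_k\prod_{l\in\Sigma\setminus k}(1+\bar z_l\xi).$$
Each $g_k$ depends only on $\tau$ and its corner $c_k-(i,j)$. By (9),
$$\sum_r\operatorname{ch}\big(x^iy^jK_r(\mu)\big)\xi^{r-1}=\chi_\tau(t^iq^j\xi)\prod_{l\notin\Sigma}(1+z_l\xi)=\sum_{k\in\Sigma}g_k\prod_{l\in[m]\setminus k}(1+z_l\xi).\tag{10}$$

Let $\Phi$ be the $\mathbb Q(q,t)$-linear map that sends $\xi^{r-1}$ to the Frobenius series of $V_r$. By (8), it sends the left side of (10) to $C_{\mu/ij}$. When the hole is the corner $c_k$, we have $\chi_\tau=1$, and so
$$\Phi\Big(\prod_{l\ne k}(1+z_l\xi)\Big)=C_{\mu\setminus c_k}=\tilde H_{\mu\setminus c_k}.$$
For a general hole, (10) therefore gives
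$$C_{\mu/ij}=\sum_{k\in\Sigma}g_k\tilde H_{\mu\setminus c_k}.\tag{11}$$

Now apply (11) to the partition $\tau$ with the hole $(0,0)$. The coefficients $g_k$ are unchanged. By (8), the left side is the Frobenius series of the restriction of $M_\tau$ to $\mathfrak S_{|\tau|-1}$, which is $\partial_{p_1}\tilde H_\tau$. The Macdonald polynomials are linearly independent, so $g_k=\gamma_{\tau,\,c_k-(i,j)}$. ∎

### Proof of Theorem C

For a proper ideal $I$ of finite colength and any generating list $w=(w_1,\dots,w_m)$ of $\omega_I$, consider
$$(1+\xi)^{1-m}\sum_r\dim K_r(w)\,\xi^{r-1}.\tag{12}$$
Appending a generator $w_{m+1}=\sum_k f_kw_k$ does not change (12). Indeed, the $S$-linear change of basis $\theta_{m+1}\mapsto\theta_{m+1}-\sum_k f_k\theta_k$ reduces to the case $w_{m+1}=0$, where (7) applies. Comparing two lists with their concatenation shows that (12) depends only on $I$.

The expression (12) is constant on $\mathbb T$-orbits. The closure of every orbit contains a monomial ideal, namely an initial ideal. So every orbit meets one of the neighbourhoods in Proposition 4. It follows that, for all $I$ and all generating lists,
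$$\dim K_r(w)=\binom{m-1}{r-1}\dim S/I.\tag{13}$$

The assertion of Theorem C, taken for all $f$, is also $\mathbb T$-invariant. We may therefore assume that Proposition 4 applies to $I$. The list $fw(I)$ generates $f\omega_I=\omega_{(I:f)}$, which has dimension $s=\dim f(S/I)$. Apply (13) to the ideal $(I:f)$, noting that it holds trivially when $s=0$. We get
$$f(x_N,y_N)P_I\cong\bigoplus_rV'_r\otimes K_r(fw(I))\cong\bigoplus_r(V'_r)^{\oplus s\binom{m-1}{r-1}}\cong\mathbb C[\mathfrak S_n]^{\oplus s}.$$
Applying this to the powers of $f-c$, for $c\in\mathbb C$, gives the statement on Jordan forms. ∎

**Scope.** Formulas (8) and (9), with Proposition 1, describe $M_{\mu/ij}$ explicitly up to the multiplicity spaces $V_r$, which do not depend on the hole. We do not construct explicit bases of the $V_r$, and we do not settle Aval's conjecture for several holes [Av2].

## References

[Av] J.-C. Aval, *Bases explicites et conjecture $n!$*, arXiv:0711.0899.

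[Av2] J.-C. Aval, *On certain spaces of lattice diagram polynomials*, arXiv:0711.0900.

[ABB] J.-C. Aval, F. Bergeron, N. Bergeron, *Lattice diagram polynomials in one set of variables*, arXiv:math/0103181.

[Be] A. Beilinson, *Coherent sheaves on $\mathbb P^n$ and problems of linear algebra*, Funct. Anal. Appl. 12 (1978).

[BBGHT] F. Bergeron, N. Bergeron, A. M. Garsia, M. Haiman, G. Tesler, *Lattice diagram polynomials and extended Pieri rules*, Adv. Math. 142 (1999), 244–334.

[BG] F. Bergeron, A. M. Garsia, *Science fiction and Macdonald's polynomials*, CRM Proc. Lecture Notes 22, AMS, 1999.

[BLV] R.-O. Buchweitz, G. Leuschke, M. Van den Bergh, *Non-commutative desingularization of determinantal varieties I*, Invent. Math. 182 (2010).

[ES] G. Ellingsrud, S. A. Strømme, *An intersection number for the punctual Hilbert scheme of a surface*, Trans. Amer. Math. Soc. 350 (1998).

[GKSX] P. L. Guo, M. Kang, C. Su, R. Xiong, *Macdonald intersections and the $N!/k$ conjecture*, arXiv:2611.09638.

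[H] M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001), 941–1006.
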